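\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[margin=3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\DeclareMathOperator{\PU}{PU}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\CH}{\mathbb{CH}^2}
\newcommand{\M}{\mathscr M}
\newcommand{\B}{\mathscr B}
\newcommand{\CC}{\mathscr C}
\newcommand{\Q}{\mathscr Q}
\newcommand{\T}{\mathscr T}
\newcommand{\W}{\mathscr W}
\newcommand{\diff}{\mathrm d}
\newcommand{\del}{\partial}
\renewcommand{\O}{\mathscr O}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
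\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Minimal Lagrangians, cusps and\\ complex hyperbolic quasi-Fuchsian space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Q$ be the space of convex cocompact representations of a closed surface group in $\PU(2,1)$ which can be deformed, through such representations, to one preserving a totally real plane. We prove that every $\rho\in\Q$ has exactly one equivariant minimal Lagrangian surface, and that this surface has no branch points. This was known near the Fuchsian locus. It follows that $\Q$ is an open subset of a holomorphic vector bundle over Teichm\"uller space, and that it carries a pseudo-K\"ahler metric, invariant under the mapping class group, whose symplectic form is Goldman's. The proof adapts Fine's method for counting minimal discs in hyperbolic 4-space. In our situation all solutions contribute positively, whilst a branch point forces a contribution of at least two. Since the total is one, there is a single solution and it is immersed.
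\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Overview and discussion}

Let $S$ be a closed oriented surface of genus $g\geq2$ and let $\rho$ be a representation of $\Gamma=\pi_1(S)$ in the isometry group of a symmetric space. If $\rho$ singles out one equivariant minimal surface, then it singles out a complex structure on $S$, and the deformation space of $\rho$ can be described by holomorphic data. Whether this happens has become a central question, largely through a conjecture of Labourie \cite{Labourie08}. It does happen for Hitchin representations in rank two. It fails for quasi-Fuchsian groups in real hyperbolic 3-space.

This article settles the question for minimal Lagrangian surfaces and quasi-Fuchsian groups in the complex hyperbolic plane $\CH$. We show that \emph{on the whole quasi-Fuchsian deformation space of the $\R$-Fuchsian groups, the equivariant minimal Lagrangian surface exists, is unique and is immersed}. Loftin and McIntosh \cite{LM13,LM19} proved this in a neighbourhood of the Fuchsian locus. To the best of our knowledge, both uniqueness and the absence of branch points were open on the rest of the space.

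The method comes from Fine's work on knots \cite{Fine}. He uses twistor lifts to give the minimal discs in $\mathbb H^4$ a smooth moduli space. He shows that the map sending a disc to its boundary knot has index zero, that branched discs occur in codimension two, and that away from these the map is proper. The resulting count is an isotopy invariant, and can be evaluated on a totally geodesic disc. We carry out the same steps with the representation $\rho$ in the role of the knot. We then use the count in the opposite direction, to prove that the branched surfaces, which were set aside in order to define it, do not exist.

In \S\ref{twistor} we describe minimal Lagrangians by holomorphic data. \S\ref{deformations} contains the deformation theory, including the analysis of branch points, and \S\ref{convergence} proves compactness. The count is defined and applied in \S\ref{counting}.

We normalise $\CH$ to have holomorphic sectional curvature $-4$. Totally real planes then have curvature $-1$, and the Ricci form is $-6\omega$, where $\omega$ is the K\"ahler form. We write $G=\PU(2,1)$, and $\T$ for the Teichm\"uller space of $S$.

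\subsection{Statement of main results}

\begin{definition}
Let $\rho\colon\Gamma\to G$. A \emph{minimal Lagrangian with holonomy $\rho$} consists of a complex structure $j$ on $S$, compatible with the orientation, and a non-constant $\rho$-equivariant map $f\colon\widetilde S\to\CH$ which is weakly conformal, harmonic and has $f^*\omega=0$. Branch points, where $\diff f=0$, are allowed. We identify two minimal Lagrangians if they differ by a diffeomorphism of $S$ isotopic to the identity and an element of $G$.
\end{definition}

Write $\M$ for the set of all minimal Lagrangians, $\B\subset\M$ for those with a branch point, and $h$ for the map sending a minimal Lagrangian to the conjugacy class of its holonomy.

The Toledo invariant of $\rho$ is a multiple of $\int_Sf^*\omega$, so it vanishes in the presence of a minimal Lagrangian. Let $\CC$ be the space of conjugacy classes of convex cocompact representations with Toledo invariant zero. Convex cocompactness is an open condition. These representations fix no point of $\CH$ or its boundary. They also have trivial centraliser, since otherwise they would preserve a complex line and have non-zero Toledo invariant. So $\CC$ is a real analytic manifold of dimension $16g-16$ \cite{Goldman}.

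A discrete faithful representation is \emph{$\R$-Fuchsian} if it preserves a totally real plane. These form a copy of $\T$ in $\CC$. The connected component $\Q\subset\CC$ containing them is the \emph{quasi-Fuchsian space} of the title. See \cite{Parker-Platis} for a survey.

\begin{theorem}\label{main}
Every $\rho\in\Q$ is the holonomy of exactly one minimal Lagrangian. This minimal Lagrangian is an immersion, and it depends real analytically on $\rho$.
\end{theorem}

Let $\W\to\T$ be the holomorphic vector bundle whose fibre over a Riemann surface $\Sigma$ is $H^1(\Sigma,K^{-2})$, the dual of the space of holomorphic cubic differentials.

\begin{corollary}\label{structure}~
\begin{enumerate}
\item There is a real analytic diffeomorphism from $\Q$ to an open subset of $\W$, equivariant for the mapping class group, which takes the $\R$-Fuchsian locus to the zero section. In particular, $\Q$ has an invariant complex structure and an equivariant holomorphic submersion to $\T$.
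\item Together with Goldman's symplectic form, this complex structure defines a pseudo-K\"ahler metric on $\Q$, of complex signature $(5g-5,\,3g-3)$.
\end{enumerate}
\end{corollary}

Theorem~\ref{main} is deduced from the following five facts.
\begin{enumerate}
\item $\M$ is a complex manifold of dimension $8g-8$ and $\B$ has complex codimension one (Theorem~\ref{smooth} and Proposition~\ref{branch}).
\item Over $\CC$, the map $h$ is a local diffeomorphism away from $\B$ (Corollary~\ref{kernel}).
\item Over $\CC$, the map $h$ has even local degree at a dense set of points of $\B$ (Theorem~\ref{even}).
\item The map $h\colon h^{-1}(\CC)\to\CC$ is proper (Theorem~\ref{proper}).
\item An $\R$-Fuchsian representation has only one minimal Lagrangian (Lemma~\ref{fuchsian}).
\end{enumerate}
The first four attach to each component of $\CC$ an integer, the number of minimal Lagrangians with a generic holonomy. They also show that this number is at least two if any surface in the component is branched (Theorem~\ref{count}).

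We do not compute this number for components other than $\Q$. Nor do we claim that the surface in Theorem~\ref{main} is embedded, or that $\rho$ has no other, non-Lagrangian, minimal surfaces.

\subsection{Remarks on the proofs}

A degree usually gives existence and nothing more, because solutions of opposite sign can cancel. Here they cannot: by Oh's second variation formula \cite{Oh}, an immersed minimal Lagrangian in a negative K\"ahler--Einstein manifold is strictly stable. This makes $h$ a covering map over a generic part of $\CC$.

The main work concerns $\B$. Branched minimal Lagrangians exist in every genus, they are limits of immersed ones, and nothing in the local geometry excludes them. To see why they count twice, consider the flat model. After a hyperk\"ahler rotation, minimal Lagrangians in $\C^2$ become holomorphic curves. The simplest branch point is the cusp, which deforms in the family
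\[
z\mapsto (z^2+2\epsilon,\ z^3+3\epsilon z),\qquad\text{with image}\quad y^2=x^3-3\epsilon^2x-2\epsilon^3 .
\]
The map moves to first order in $\epsilon$. Its image moves only to second order, and to this order $\epsilon$ and $-\epsilon$ have the same effect. We prove that stability controls the motion of the \emph{image} by that of the holonomy, uniformly as a branch point forms (Proposition~\ref{estimate}). This forces the holonomy, too, to move to exactly second order in $\epsilon$.

The first order variation here is a forced Jacobi field in the sense of B\"ohme and Tromba \cite{Bohme-Tromba}. The multiplicity two is familiar from algebraic geometry, where it is the weight of a cuspidal rational curve in a K3 surface \cite{Beauville,FGS}. We use neither of these results.

\subsection{Context: minimal surfaces and surface groups}

Uniqueness of the equivariant minimal surface is due to Schoen \cite{Schoen} for pairs of Fuchsian representations, to Labourie \cite{Labourie07} and Loftin \cite{Loftin} for the Hitchin component of $\SL(3,\R)$, to Labourie \cite{Labourie17} for all Hitchin components in rank two, and to Collier, Tholozan and Toulisse \cite{CTT} for maximal representations in rank two. It fails in higher rank \cite{Markovic,Sagman-Smillie}.

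In $\mathbb H^3$, Uhlenbeck \cite{Uhlenbeck} proved uniqueness near the Fuchsian locus. Further away there can be arbitrarily many minimal surfaces \cite{Anderson,Huang-Wang}. The equation for minimal Lagrangians in $\CH$ closely resembles Uhlenbeck's, so it is perhaps surprising that the global answer is different.

\subsection{Context: minimal Lagrangians}

Loftin and McIntosh \cite{LM13} constructed minimal Lagrangians in $\CH$ from small cubic differentials, and Huang, Loftin and Lucia \cite{HLL} studied larger ones. In \cite{LM19}, Loftin and McIntosh parametrised equivariant minimal immersions by Higgs bundles. The identification of $\M\setminus\B$ with $\W$ is theirs. What is new here is that the holonomy map inverts over all of $\Q$.

Y.-I.~Lee \cite{Lee} used stability and a continuity argument to deform branched minimal Lagrangians in closed negative K\"ahler--Einstein surfaces. The existence of \emph{some} possibly branched surface in Theorem~\ref{main} is close to her work, and is the easier part of the statement.

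The reduction argument behind the second part of Corollary~\ref{structure} is of a standard kind. Compare Hitchin \cite{Hitchin}, Donaldson \cite{Donaldson}, who obtains a hyperk\"ahler metric near the Fuchsian locus for $\mathbb H^3$, and Collier, Toulisse and Wentworth \cite{CTW}. Theorem~\ref{main} is what makes the resulting structure global.

\section{The twistor geometry of minimal Lagrangians}\label{twistor}

In this section we translate minimal Lagrangians, with or without branch points, into holomorphic data (Proposition~\ref{correspondence}). For immersions the material can be found in \cite{LM19}.

\subsection{The twistor lift}

Let $\Sigma=(S,j)$, with canonical bundle $K$, and let $f\colon\widetilde S\to\CH$ be equivariant. The pull-back of $T\CH$ descends to a Hermitian bundle $V\to\Sigma$ of rank two, which its connection makes holomorphic. Decompose the derivative of $f$ by type:
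\[
\diff f=\phi+\psi^*,\qquad \phi\in\Omega^{1,0}(V),\quad \psi\in\Omega^{1,0}(V^*).
\]
Then $f$ is harmonic if and only if $\phi$ and $\psi$ are holomorphic, and weakly conformal if and only if $\psi(\phi)=0$. The form $f^*\omega$ is a positive multiple of $|\phi|^2-|\psi|^2$ times the area form.

\begin{lemma}\label{lift}
If $f$ is a minimal Lagrangian, there is a unique holomorphic section $\sigma$ of $\Lambda^2V^*$ with $\psi=\sigma(\phi,\cdot)$. It has length one and is parallel. Conversely, if $f$ is non-constant and harmonic, and $\psi=\sigma(\phi,\cdot)$ for a nowhere vanishing holomorphic $\sigma$, then $f$ is a minimal Lagrangian.
\end{lemma}

\begin{proof}
Since $\psi(\phi)=0$, the equation defines $\sigma$ away from the finitely many zeros of $\phi$. There $\sigma$ is holomorphic and $|\sigma|=|\psi|/|\phi|=1$, so it extends over the zeros. A holomorphic section of constant length is parallel.

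For the converse, $\psi(\phi)=\sigma(\phi,\phi)=0$, so $f$ is weakly conformal. Put $u=\log|\sigma|^2$. The bundle $\Lambda^2V^*$ is pulled back from the canonical bundle of $\CH$, so $i\del\bar\del u=-6f^*\omega$. For a constant $c>0$, this reads
\[
-\diff^*\diff u=c\,(e^u-1)|\phi|^2 .
\]
Multiplying by $u$ and integrating shows that $u=0$. Hence $|\phi|=|\psi|$ and $f^*\omega=0$.
\end{proof}

The unit circle bundle of the canonical bundle of $\CH$ sits in the twistor space as the equators of the fibres. Up to a constant phase, $\sigma$ is the Eells--Salamon lift of $f$ \cite{Eells-Salamon}.

\begin{remark}
Fine refines his count by a relative Euler number of the normal bundle. In those terms we are counting the surfaces with the largest possible Euler number. Indeed, by Webster's formula \cite{Webster}, a minimal immersion with Toledo invariant zero has normal Euler number $2g-2$ minus the number of zeros of $\phi$ and $\psi$. If there are no zeros then $\sigma$ exists and is nowhere vanishing, so $f$ is Lagrangian. This is a theorem of Wolfson \cite{Wolfson}.
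\end{remark}

\subsection{Tangent planes and the second fundamental form}

Let $f$ be a minimal Lagrangian. Its branch divisor $B$ is the zero divisor of $\phi$. The section $\phi$ generates a holomorphic line subbundle $T\subset V$ with $T\cong K^{-1}(B)$, and $\sigma$ identifies $V/T$ with $T^{-1}$.

Choose a local unitary frame $e_1,e_2$ with $e_1\in T$ and $\sigma(e_1,e_2)=1$. In a holomorphic coordinate $z$, write $\phi=a\,e_1\diff z$. Then
\begin{equation}\label{df}
\diff f=a\,e_1\,\diff z+\bar a\,e_2\,\diff\bar z .
\end{equation}
At a branch point of order $k$, the function $a$ is $z^k$ times a smooth non-vanishing function. The tangent planes of $f$ therefore extend across the branch points, to the smooth real subbundle
\[
P=\{we_1+\bar we_2: w\in\C\}\subset V .
\]
Since $\sigma$ is parallel, the connection has the form $\nabla e_1=\theta e_1+\beta e_2$, $\nabla e_2=-\bar\beta e_1-\theta e_2$, with $\theta$ imaginary. The component of the derivative of a section of $P$ which is orthogonal to $P$ is then
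\begin{equation}\label{sff}
\big(\nabla(we_1+\bar we_2)\big)^\perp=-\bar\beta\bar w\,e_1+\beta w\,e_2 .
\end{equation}
Globally, $\beta$ is a section of $K\otimes T^{-2}$. The curvature of $V$ is a combination of $\phi\wedge\phi^*$ and $\psi^*\wedge\psi$, which preserve $T$. So $\beta$ is holomorphic. This means that $-\beta^*$ is the harmonic representative of the class $\xi\in H^1(T^2)$ of the extension
\begin{equation}\label{extension}
0\to T\to V\to T^{-1}\to0,
\end{equation}
with respect to the metric on $T$ induced by $f$.

\begin{definition}
A minimal Lagrangian is an \emph{ordinary cusp} if $B$ consists of a single point $p$, with multiplicity one, and $\beta(p)\neq0$.
\end{definition}

\begin{lemma}\label{schwarz}
A minimal Lagrangian has $\deg B<2g-2$. It is 1-Lipschitz with respect to the hyperbolic metric of $\Sigma$.
\end{lemma}

\begin{proof}
By the Gauss equation, the induced metric has curvature at most $-1$ away from $B$. Its total curvature is $2\pi(2-2g+\deg B)$, which gives the first claim. The second is the Ahlfors--Schwarz lemma, which allows the metric to have zeros.
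\end{proof}

\subsection{From holomorphic data to surfaces}

\begin{definition}
A \emph{pair} on $\Sigma$ is a holomorphic bundle $V$ of rank two, with a holomorphic volume form $\sigma$, together with a non-zero $\phi\in H^0(K\otimes V)$ having fewer than $2g-2$ zeros, counted with multiplicity.
\end{definition}

We use the following form of the non-abelian Hodge theorem. Recall that a Higgs bundle $(E,\Phi)$ of degree zero is stable if every proper non-zero $\Phi$-invariant subbundle has negative degree.

\begin{theorem}[Hitchin \cite{Hitchin}, Simpson \cite{Simpson}; see also \cite{BGG}]\label{NAH}
A stable Higgs bundle $(E,\Phi)$ of degree zero has a Hermitian metric, unique up to scale, for which $D=\nabla+\Phi+\Phi^*$ is flat. The holonomy of $D$ is irreducible.

Suppose that $E=V\oplus L$, with ranks two and one, and that $\Phi$ is off-diagonal. Then the splitting is orthogonal, $D$ preserves a Hermitian form of signature $(2,1)$, and $L$ defines an equivariant harmonic map $f$ to $\CH$. Moreover $f^*T\CH=\Hom(L,V)$, and the two blocks of $\Phi$ are $\phi$ and $\psi$.
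\end{theorem}

For a stable Higgs bundle, the linearisation of the equation for the metric is invertible, once the scale is fixed. By the implicit function theorem, the metric depends real analytically on $j$ and on the Higgs bundle. So do the holonomy and the harmonic map.

\begin{proposition}\label{correspondence}
The assignment $f\mapsto(V,\sigma,\phi)$ is a bijection from $\M$ to the set of isomorphism classes of pairs over points of $\T$.
\end{proposition}

\begin{proof}
Given a pair, put
\begin{equation}\label{higgs}
E=V\oplus\O,\qquad \Phi=\begin{pmatrix}0&\phi\\ \sigma(\phi,\cdot)&0\end{pmatrix}.
\end{equation}
At a generic point, $\Phi$ is nilpotent with a single Jordan block. Its only proper non-zero invariant subbundles are therefore $T$ and $T\oplus\O$. Both have degree $2-2g+\deg B<0$, so $(E,\Phi)$ is stable. Theorem~\ref{NAH} gives a harmonic map, which is a minimal Lagrangian by Lemma~\ref{lift}.

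Conversely, a minimal Lagrangian gives a pair, by Lemmas~\ref{lift} and~\ref{schwarz}. Use the pulled-back metric on $V$ and the constant metric on $\O$. The connection $D$ is then the pull-back of the flat connection on $\C^{2,1}$, twisted by the dual of the tautological line. Its curvature is a multiple of $f^*\omega$, so vanishes. By the uniqueness in Theorem~\ref{NAH}, the two constructions are inverse to each other.
\end{proof}

\section{Deformation theory}\label{deformations}

The main results of this section are:
\begin{itemize}
\item Theorem~\ref{smooth}: the moduli space $\M$ is smooth, even along $\B$.
\item Proposition~\ref{branch}: $\B$ has complex codimension one, and ordinary cusps are dense in it.
\item Proposition~\ref{estimate}: the holonomy controls normal variations, uniformly up to $\B$.
\item Theorem~\ref{even}: $h$ has even local degree at an ordinary cusp.
\end{itemize}

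\subsection{Smoothness of the moduli space}

\begin{theorem}\label{smooth}
$\M$ is a complex manifold of dimension $8g-8$. Near any point of $\M$ there are representatives $(j_m,\rho_m,f_m)$ depending real analytically on $m$. We may take $j_m$ to be independent of $m$ near a given point of $S$.
\end{theorem}

\begin{proof}
For fixed $j$, deformations of a pair are governed by the hypercohomology of the complex
\[
\End_0V\to K\otimes V,\qquad A\mapsto A\phi
\]
(compare Thaddeus \cite{Thaddeus}). A trace-free endomorphism killing $\phi$ is a section of $T^2$, which has negative degree. So $\mathbb H^0=0$. For the same reason, pairs have no automorphisms.

By Serre duality, $\mathbb H^2$ is dual to the space of $\chi\in H^0(V^*)$ for which $\phi\otimes\chi$ has no trace-free part. A scalar endomorphism of rank at most one is zero, so $\chi=0$ and $\mathbb H^2=0$. Riemann--Roch now gives $\dim\mathbb H^1=2(g-1)+3(g-1)$.

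Next let $j$ vary in a holomorphic slice for $\T$. A non-zero holomorphic quadratic differential cannot vanish on an open set, so the slice can be spanned by Beltrami differentials which vanish near a given point. As there are no obstructions or automorphisms, the Kuranishi family is smooth, of dimension $(5g-5)+(3g-3)$, and gives a chart for $\M$. The analytic dependence was noted after Theorem~\ref{NAH}.

Finally, an irreducible representation has at most one equivariant harmonic map for each $j$. So $\M$ injects continuously into the product of $\T$ with the space of conjugacy classes of irreducible representations, and is Hausdorff.
\end{proof}

We will need to recognise tangent vectors in terms of maps. Consider a first order deformation of $(j,\rho,f,\sigma)$ which preserves equivariance, the holomorphicity of $\phi$ and $\sigma$, and the relation $\psi=\sigma(\phi,\cdot)$. It gives a first order deformation of the pair, and so, as $\mathbb H^2=0$, a tangent vector $v$ to $\M$. The linearised equation for the metric in Theorem~\ref{NAH} has a unique solution. Hence the given deformation agrees with the derivative of $(j_m,\rho_m,f_m)$ along $v$, up to a smooth vector field on $S$ and an infinitesimal isometry of $\CH$.

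\subsection{Maps with branch points}

\begin{proposition}\label{branch}
The open set $\M\setminus\B$ is biholomorphic to $\W$. The closed set $\B$ is a finite union of holomorphic images of manifolds of complex dimension at most $8g-9$. Ordinary cusps are dense in $\B$.
\end{proposition}

\begin{proof}
By \eqref{extension}, a point of $\M$ with $\deg B=b$ is the same thing as a triple $(\Sigma,B,\xi)$ with $\xi\in H^1(K^{-2}(2B))$. For each $b<2g-2$, these triples form a vector bundle over the space of $(\Sigma,B)$. Its total space has dimension
\[
(3g-3)+b+(5g-5-2b)=8g-8-b ,
\]
and maps holomorphically and injectively to $\M$. Taking $b=0$ gives the first claim, and $b\geq1$ gives the second.

Over a Kuranishi chart, $\phi$ is a holomorphic section of a rank two bundle on the universal curve. Every component of its zero set has dimension at least $8g-9$. The projection of the zero set to $\M$ is finite and has image $\B$. So $\B$ has dimension at least $8g-9$ at each of its points, and the stratum $b=1$ is dense in $\B$.

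Now fix $\Sigma$ and $B=p$. The form $\beta$ depends real analytically on $\xi\in H^1(T^2)$, so it suffices to find one $\xi$ with $\beta(p)\neq0$. As $t\to0$, the metric on $T$ corresponding to $t\xi$ converges to that corresponding to $0$. So $-\beta_{t\xi}^*/t$ converges to the representative of $\xi$ which is harmonic for this fixed metric. By Serre duality, every holomorphic section of $K\otimes T^{-2}$ arises as a limit of $\beta_{t\xi}/t$. This line bundle has degree $6g-8\geq2g$, so it has a section which does not vanish at $p$.
\end{proof}

\subsection{A uniform stability estimate}

Fix $m_0\in h^{-1}(\CC)$, represented by $(j_0,\rho_0,f_0)$. To compare surfaces with different holonomies, we place them in one manifold with a varying metric.

Let $N\subset\CH/\rho_0(\Gamma)$ be a relatively compact open neighbourhood of $f_0(S)$. Let $U\subset N$ be a union of small disjoint balls, centred at the images of the branch points of $f_0$. Choose a smooth local lift of $\CC$ to $\Hom(\Gamma,G)$. For $\rho$ near $\rho_0$, the Ehresmann--Thurston principle gives a complex hyperbolic structure on $N$ with holonomy $\rho$, whose developing map depends smoothly on $\rho$ and is the inclusion when $\rho=\rho_0$. Using a cut-off function, we modify the developing map to equal the inclusion on one lift of each ball. We obtain a smooth family of complex hyperbolic metrics $g_\rho$ on $N$, with
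\begin{equation}\label{fixed}
g_\rho=g_{\rho_0}\quad\text{on }U .
\end{equation}
For $m$ near $m_0$, we now regard $f_m$ as a minimal Lagrangian $S\to(N,g_{h(m)})$, depending smoothly on $m$. For $v\in T_m\M$, write $\dot f_v$ for the derivative of $f_m$ along $v$, and $\nu_v$ for its component orthogonal to $P$.

\begin{proposition}\label{estimate}
Let $A\subset S$ be a compact set containing no branch point of $f_0$. There is a constant $C$ such that, for all $m$ near $m_0$ and all $v\in T_m\M$,
\[
\|\nu_v\|_{L^2(A)}\leq C\,|\diff h(v)| .
\]
\end{proposition}

\begin{proof}
Both sides are continuous in $(m,v)$ and $\M\setminus\B$ is dense. So we may assume that $f=f_m$ is an immersion, provided that $C$ does not depend on $m$. Enlarge $A$ so that it contains $f_m^{-1}(N\setminus U)$ for all $m$ near $m_0$. Choose a compact neighbourhood $A'$ of $A$ which still avoids the branch points of $f_0$. On $A'$ the maps $f_m$ are immersions with uniformly bounded geometry.

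Put $\nu=\nu_v$ and $\alpha=\omega(\nu,\diff f(\cdot))$. For a closed minimal Lagrangian immersion in a K\"ahler manifold, Oh \cite{Oh} shows that the second variation of area is $\int|\diff\alpha|^2+|\diff^*\alpha|^2-\mathrm{Ric}(\nu,\nu)$. In our case this is
\[
I(\nu,\nu)=\int_S|\diff\alpha|^2+|\diff^*\alpha|^2+6|\alpha|^2 ,
\]
taken with respect to the induced metric. The interior elliptic estimate for $\diff+\diff^*$ on $A'$ then gives
\begin{equation}\label{coercive}
\|\nu\|^2_{W^{1,2}(A)}\leq C\,I(\nu,\nu).
\end{equation}

Let $k$ be the derivative of $g_\rho$ along $\diff h(v)$. Differentiating the condition that $f_m$ is stationary for $g_{h(m)}$ gives $I(\nu,\eta)=-\Lambda(\eta)$ for all normal fields $\eta$. Here $\Lambda(\eta)$ is the derivative, in the direction $k$, of the first variation of area along $\eta$. It is the integral of an expression bilinear in $(k,\nabla k)$ and $(\eta,\nabla\eta)$, with bounded coefficients. By \eqref{fixed}, the integrand is supported in $A$. So
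\[
I(\nu,\nu)\leq C\,|\diff h(v)|\,\|\nu\|_{W^{1,2}(A)} .
\]
Together with \eqref{coercive}, this proves the estimate.
\end{proof}

\begin{corollary}\label{kernel}
Let $m_0\in h^{-1}(\CC)$.
\begin{enumerate}
\item If $f_0$ is an immersion, then $\diff h$ is an isomorphism at $m_0$.
\item If $f_0$ has a single branch point $p$, of order one, then $\ker\diff h$ has real dimension two. For non-zero $v\in\ker\diff h$, the variation $\dot f_v$ is a section of $P$ which does not vanish at $p$.
\end{enumerate}
\end{corollary}

\begin{proof}
Let $v\in\ker\diff h$. By Proposition~\ref{estimate}, $\dot f_v$ is a section of $P$. So away from the branch points, $\dot f_v=\diff f_0(X)$ for a vector field $X$. Since the maps $f_m$ are conformal, the variation of $j$ is $\mathcal L_Xj_0$. If $X$ is smooth on all of $S$, then the deformation is a reparametrisation and $v=0$. As $\M$ and $\CC$ have the same real dimension, this proves the first part.

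For the second, take $j_m$ independent of $m$ near $p$, and let $z$ be a holomorphic coordinate centred at $p$. Then $X^{1,0}$ is holomorphic on a punctured neighbourhood of $p$. Since $|\diff f_0|$ is comparable to $|z|$, it has at most a simple pole, with principal part $\epsilon z^{-1}\del_z$ say. By the previous paragraph, $v\mapsto\epsilon$ is injective. By \eqref{df}, $\dot f_v(p)\neq0$ whenever $\epsilon\neq0$.

It remains to realise every $\epsilon\in\C$. Let $X$ be a vector field on $S\setminus\{p\}$ with $X^{1,0}=\epsilon z^{-1}\del_z$ near $p$. Both $\mathcal L_Xj_0$ and, by \eqref{df}, $\diff f_0(X)$ extend smoothly over $p$. Use them to deform $j_0$ and $f_0$ to first order, keeping $\rho_0$ fixed and moving $\sigma$ by parallel transport. Away from $p$ this is the deformation induced by $X$, because $\sigma$ is parallel. So it satisfies the linearised equations there, and hence everywhere by continuity. By the discussion following Theorem~\ref{smooth}, it defines $v\in\ker\diff h$ with the required principal part.
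\end{proof}

\subsection{The holonomy map at an ordinary cusp}

\begin{lemma}\label{second-order}
Let $m_0\in h^{-1}(\CC)$ be an ordinary cusp. Let $m(t)$ be a smooth path with $m(0)=m_0$ and $0\neq\dot m(0)\in\ker\diff h$. Then the second derivative of $h(m(t))$ at $t=0$ is non-zero.
\end{lemma}

\begin{proof}
Suppose not. Then $\diff h(\dot m(t))=O(t^2)$. Write $f_t=f_{m(t)}$. By Proposition~\ref{estimate}, the normal component of $\del_tf_t$ is $O(t^2)$ in $L^2$ on each compact subset of $S\setminus\{p\}$.

Take a holomorphic coordinate $z=x+iy$ centred at $p$, and a chart on $N$ around $f_0(p)$. Consider the function
\[
\tau(t,z)=\del_tf_t\wedge\del_xf_t\wedge\del_yf_t\in\Lambda^3\R^4 .
\]
It involves only the normal component of $\del_tf_t$, so $\del_t\tau(0,z)=0$ for $z\neq0$. But $\tau$ is smooth across $z=0$, and we can compare this with its Taylor expansion there.

Write $W=\del_tf_t|_{t=0}$. Let $u_x(z)$ and $u_y(z)$ be the linear parts of $\del_xf_0$ and $\del_yf_0$, both of which vanish at $z=0$. The term of $\del_t\tau$ containing $\del_t^2f_t$ is $O(|z|^2)$. So the vanishing of the linear part of $\del_t\tau(0,z)$ says that, for all $z$,
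\begin{equation}\label{linear-part}
W(0)\wedge\del_xW(0)\wedge u_y(z)+W(0)\wedge u_x(z)\wedge\del_yW(0)=0 .
\end{equation}
By \eqref{df}, for $z\neq0$ the vectors $u_x(z),u_y(z)$ are a basis of the plane $P_p$. Moreover $u_x$ and $u_y$ are both isomorphisms $\C\to P_p$.

By Corollary~\ref{kernel}, $W(0)$ is a non-zero vector in $P_p$. Choose $z$ with $u_x(z)=W(0)$. The second term of \eqref{linear-part} then vanishes, and the first shows that $\del_xW(0)\in P_p$. Choosing instead $u_y(z)=W(0)$ gives $\del_yW(0)\in P_p$.

Since $\diff f_0$ vanishes at $p$, these coordinate derivatives are the covariant derivatives of $W$ at $p$. So $(\nabla W)^\perp$ vanishes at $p$. However, $W$ is a section of $P$ with $W(p)\neq0$, and $\beta(p)\neq0$. This contradicts \eqref{sff}.
\end{proof}

\begin{theorem}\label{even}
An ordinary cusp $m_0\in h^{-1}(\CC)$ is an isolated point of its fibre under $h$, and the local degree of $h$ at $m_0$ is even.
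\end{theorem}

\begin{proof}
By Corollary~\ref{kernel}, $\diff h$ has corank two at $m_0$. So there are coordinates, centred at $m_0$ and $h(m_0)$, in which
\[
h(s,\zeta)=(s,H(s,\zeta)),\qquad s\in\R^{16g-18},\quad\zeta\in\R^2,
\]
with $\diff H=0$ at the origin. Write $H(0,\zeta)=q(\zeta)+O(|\zeta|^3)$, where $q\colon\R^2\to\R^2$ is quadratic. Lemma~\ref{second-order}, applied to the path $(0,t\zeta)$, shows that $q(\zeta)\neq0$ for $\zeta\neq0$.

Hence the origin is isolated in its fibre, and the local degree is the winding number of $q$ on the unit circle. This is even, because $q(-\zeta)=q(\zeta)$.
\end{proof}

\section{Convergence of minimal Lagrangians}\label{convergence}

In this section we prove that the holonomy map is proper. The control of the complex structures is the same argument as in the proof that the energy of a convex cocompact representation is proper on $\T$ \cite{Goldman-Wentworth}.

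\begin{theorem}\label{proper}
The map $h\colon h^{-1}(\CC)\to\CC$ is proper.
\end{theorem}

\begin{proof}
Let $(j_n,\rho_n,f_n)$ be minimal Lagrangians, with $\rho_n$ converging to a representation $\rho$ whose class lies in $\CC$. For $\gamma\in\Gamma$, write $\ell_n(\gamma)$ for its length in the hyperbolic metric of $j_n$, and $\ell_*(\gamma)$ for its length in a fixed hyperbolic metric.

The orbit maps of representations near a convex cocompact one are quasi-isometric embeddings with uniform constants (see, for example, \cite{Guichard-Wienhard}). So there is $c>0$ such that $\rho_n(\gamma)$ has translation length at least $c\,\ell_*(\gamma)$ for all $\gamma$ and all large $n$. By Lemma~\ref{schwarz}, this translation length is at most $\ell_n(\gamma)$. Hence
\begin{equation}\label{lengths}
\ell_n(\gamma)\geq c\,\ell_*(\gamma)\qquad\text{for all }\gamma\in\Gamma .
\end{equation}
In particular the systoles of the $j_n$ are bounded below. By Mumford's compactness theorem, there are mapping classes $\eta_n$ for which $\eta_n^*j_n$ stays in a compact subset of $\T$. The images under $\eta_n$ of a fixed filling system of curves then have bounded $\ell_n$-length, and so bounded $\ell_*$-length by \eqref{lengths}. This leaves finitely many possibilities for $\eta_n$. After passing to a subsequence and applying diffeomorphisms isotopic to the identity, $j_n$ converges smoothly.

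Fix $o\in\widetilde S$. The maps $f_n$ are uniformly Lipschitz, so each generator of $\rho_n(\Gamma)$ moves $f_n(o)$ a bounded distance. If $f_n(o)$ accumulated at a point of $\del\CH$, that point would be fixed by $\rho(\Gamma)$. So $f_n(o)$ is bounded. By elliptic estimates for harmonic maps, a subsequence converges smoothly to a $\rho$-equivariant map $f$ which is harmonic, weakly conformal and Lagrangian. It is not constant, since $\rho$ has no fixed point.

The bundles $V_n$, with their connections and the sections $\phi_n,\psi_n$, converge to those of $f$. The forms $\sigma_n$ converge at any point where $\phi\neq0$, and hence everywhere, since they are parallel. So the subsequence converges in $\M$.
\end{proof}

\section{Counting minimal Lagrangians}\label{counting}

\subsection{The invariant}

\begin{theorem}\label{count}
Let $\CC'$ be a connected component of $\CC$. The set $\CC'\setminus h(\B)$ is open and dense, and each of its points is the holonomy of the same finite number $n(\CC')$ of minimal Lagrangians. If $n(\CC')\leq1$, then no branched minimal Lagrangian has holonomy in $\CC'$.
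\end{theorem}

\begin{proof}
By Theorem~\ref{proper}, $h(\B)\cap\CC'$ is closed in $\CC'$. By Proposition~\ref{branch}, it is covered by the images of finitely many manifolds of real dimension at most $\dim\CC'-2$. Its complement is therefore dense, and is connected because a generic path misses these images. Over the complement, $h$ is a proper local diffeomorphism, by Corollary~\ref{kernel}. So it is a finite covering, possibly empty. We let $n(\CC')$ be the number of sheets.

Suppose that the open set $h^{-1}(\CC')$ meets $\B$. By Proposition~\ref{branch}, it contains an ordinary cusp $m_0$. Let $O$ be a small closed ball around $m_0$ containing no other point of its fibre. By Theorem~\ref{even}, every regular value of $h$ close enough to $h(m_0)$ has an even number of preimages in $O$.

Now $\M\setminus\B$ is dense, $h$ is an open map there, and $h(\B)$ has empty interior in $\CC'$. So there are points $m\in O$, arbitrarily close to $m_0$, with $h(m)\notin h(\B)$. Such a value $h(m)$ is regular and has at least one preimage in $O$. It therefore has at least two, and $n(\CC')\geq2$.
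\end{proof}

\subsection{Proof of Theorem~\ref{main}}

\begin{lemma}\label{fuchsian}
An $\R$-Fuchsian representation $\rho$ is the holonomy of exactly one minimal Lagrangian, which is a diffeomorphism onto the invariant totally real plane.
\end{lemma}

\begin{proof}
Let $\Pi$ be the invariant plane. The uniformisation of $\Pi/\rho(\Gamma)$ gives one minimal Lagrangian. Let $f$ be any other. The squared distance to $\Pi$ is convex, and strictly convex off $\Pi$. Its composition with $f$ is a subharmonic function on the closed surface $S$, so is constant. Since $f$ is not constant, strict convexity shows that $f$ takes values in $\Pi$.

So $f$ descends to a weakly conformal homotopy equivalence $S\to\Pi/\rho(\Gamma)$. Orient the target so that this has degree one. It is then a holomorphic map of degree one, and hence a biholomorphism.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
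By Lemma~\ref{fuchsian}, an $\R$-Fuchsian representation does not lie in $h(\B)$, and $n(\Q)=1$. By Theorem~\ref{count}, $h(\B)$ is disjoint from $\Q$. So every $\rho\in\Q$ has exactly one minimal Lagrangian, and it is immersed. The map $h\colon h^{-1}(\Q)\to\Q$ is a real analytic bijection with invertible derivative, so its inverse is real analytic.
\end{proof}

\subsection{Proof of Corollary~\ref{structure}}

The inverse of $h$ embeds $\Q$ as an open subset of $\M\setminus\B=\W$. Every step of the construction commutes with the mapping class group. The class $\xi$ vanishes precisely when $\beta$ does, which by \eqref{sff} means that $f$ is totally geodesic. This proves the first part.

For the second, fix a smooth $\SU(2)$-bundle $(V,\sigma)$. Describe pairs as triples $(j,\nabla,\phi)$, where $j$ lies in a holomorphic slice for $\T$, $\nabla$ is an $\SU(2)$-connection and $\phi$ is a holomorphic $V$-valued $(1,0)$-form. Write a tangent vector to the space of triples as $v=(\dot\jmath,A,\dot\phi)$. The complex structure $J$ on this space multiplies $A^{0,1}$, the $V$-valued 1-form $\dot\phi$, and the Beltrami differential of $\dot\jmath$ by $i$.

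With $\Phi$ as in \eqref{higgs}, put $D=\nabla+\Phi+\Phi^*$ and define
\[
\Omega(v_1,v_2)=-\int_S\tr(\dot D_1\wedge\dot D_2).
\]
When $D$ is flat and the $\dot D_i$ preserve flatness to first order, this is Goldman's form \cite{Goldman}, up to a constant factor.

Any two matrices of the form \eqref{higgs} satisfy $\tr(\Phi_1\Phi_2)=\sigma(\phi_1,\phi_2)+\sigma(\phi_2,\phi_1)=0$. Hence
\[
\Omega(v_1,v_2)=-\int_S\tr(A_1\wedge A_2)-2\re\int_S\tr(\dot\Phi_1\wedge\dot\Phi_2^*).
\]
Both terms are $J$-invariant and, for a constant $c>0$,
\begin{equation}\label{signature}
\Omega(v,Jv)=c\left(\|A^{0,1}\|^2+\|\dot\Phi^{1,0}\|^2-\|\dot\Phi^{0,1}\|^2\right).
\end{equation}
The last term vanishes when $\dot\jmath=0$. In particular, \eqref{signature} is positive definite along the orbits of the $\SL(2,\C)$ gauge group.

Consider a triple with $D$ flat, and let $\mathcal H$ be the $\Omega$-orthogonal space to its gauge orbit. It is $J$-invariant. It is also a complement to the orbit, since projecting to it amounts to inverting the linearised equation in Theorem~\ref{NAH}. So $\mathcal H$ is identified complex linearly with $T\M$.

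We claim that vectors in $\mathcal H$ preserve flatness to first order. For every triple, the off-diagonal part of the curvature of $D$ vanishes because $\phi$ is holomorphic. The traces of the diagonal blocks vanish because $|\phi|=|\sigma(\phi,\cdot)|$. What remains is an $\mathfrak{su}(2)$-valued 2-form. Integration by parts shows that its derivative along $v$ vanishes precisely when $v$ is $\Omega$-orthogonal to the $\SU(2)$ gauge orbit. This proves the claim.

So $\Omega|_{\mathcal H}$ is the pull-back of Goldman's form by $h$, and this form has type $(1,1)$. It is closed and non-degenerate on $\Q$, which is therefore pseudo-K\"ahler.

As $\Q$ is connected, we can compute the signature at an $\R$-Fuchsian point. By \eqref{signature}, the metric is positive on the subspace $\dot\jmath=0$, which has dimension $5g-5$. Now deform the hyperbolic metric on $S$ by a harmonic Beltrami differential $\mu$. To first order, a unit $(1,0)$-coframe $\vartheta$ changes by $\mu\bar\vartheta$ and the Levi-Civita connection form does not change. The corresponding vector has $A=0$ and $\dot\Phi$ of type $(0,1)$. These vectors form a $J$-invariant space and preserve flatness, so they lie in $\mathcal H$. By \eqref{signature}, they span a negative subspace of dimension $3g-3$. This completes the proof. \qed

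\end{document}
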